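\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{N-1}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rem}{Remark}[section]
\newtheorem{Assum}{Assumption}[section]
\newtheorem*{Not}{Notations}

\begin{document}
\title[Supercritical problems without symmetry]{Infinitely many positive solutions for the supercritical Brezis--Nirenberg and Joseph--Lundgren problems. The non-symmetric case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study positive solutions of the Dirichlet problems for
\[
-\Delta u=u^p+\lambda u\qquad\text{and}\qquad-\Delta w=\mu(1+w)^p
\]
in a smooth, bounded, strictly star-shaped domain of $\R^N$. Here $p>5$ if $N=3$, and $\frac{N+2}{N-2}<p<\frac{N+1}{N-3}$ if $N\ge4$. In a ball, ODE methods show that the solution branch oscillates around a singular solution, so that one value of the parameter carries infinitely many solutions. We prove that this happens in a generic domain, with no symmetry and with no assumption that $p$ is close to the critical exponent. First we show that, in every strictly star-shaped domain, large solutions approach solutions with finitely many interior singular points. Then we show that, in a generic domain, there are finitely many such limits and each has one singular point. We also find the exact, oscillating, relation between the parameter and the maximum of the solution.
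\end{abstract}

\maketitle

\section{Introduction and main results}

The subject of this paper is the problem
\begin{equation}\label{P}\tag{$P_\lambda$}
\begin{cases}
-\Delta u=u^p+a\lambda u,\quad u>0,&\text{in }\Omega,\\
\quad\ \ u=b\lambda,&\text{on }\partial\Omega,
\end{cases}
\end{equation}
where $\Omega\subset\R^N$ is smooth and bounded, $N\ge3$, $p>\frac{N+2}{N-2}$, $\lambda>0$, and $(a,b)$ is $(1,0)$ or $(0,1)$. The first choice is the Brezis--Nirenberg problem \cite{BN} with a supercritical exponent. For the second choice, $w=u/\lambda-1$ solves the Joseph--Lundgren problem
\begin{equation}\label{JL}
-\Delta w=\mu(1+w)^p\ \text{ in }\Omega,\qquad w=0\ \text{ on }\partial\Omega,\qquad\mu=\lambda^{p-1}.
\end{equation}
By a solution we mean a pair $(\lambda,u)$ with $u\in C^2(\overline\Omega)$.

In 1973, Joseph and Lundgren \cite{JL} described all positive solutions of \eqref{JL} in a ball. Suppose that $p$ is supercritical and below a threshold $p_{JL}$, which is infinite for $N\le10$. Then the solutions form a curve that tends to a singular solution, while the parameter oscillates around its limit. At the limit value there are infinitely many solutions. The same picture for the Brezis--Nirenberg problem in a ball is due to Budd and Norbury \cite{BuN}, Merle and Peletier \cite{MP}, Dolbeault and Flores \cite{DF}, and Guo and Wei \cite{GW}; see also \cite{KS}. All these proofs use radial symmetry.

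Much less is known in other domains. Dancer \cite{D1,D2} obtained infinitely many turning or bifurcation points for supercritical problems, by real analyticity and the growth of the Morse index. This does not give many solutions for one value of the parameter. D\'avila and Dupaigne \cite{DD} constructed singular solutions in small perturbations of a ball. Singular extremal solutions in convex domains were recently found in \cite{PTZ}, for $N\ge10$ and a nonlinearity adapted to the domain. The closest multiplicity results are the bubble towers of del Pino, Dolbeault and Musso \cite{DDM} and of Ge, Jing and Pacard \cite{GJP}. There the number of bubbles is fixed first, and then $p$ is taken close to $\frac{N+2}{N-2}$.

This leaves open whether the oscillation and the infinite multiplicity are special to the ball. To our knowledge, they have not been established in any domain without symmetry. We show that they are the typical behavior, under the following standing hypothesis.

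\begin{Assum}\label{A}
$\frac{N+2}{N-2}<p<\frac{N+1}{N-3}$, where the upper bound is $+\infty$ if $N=3$, and
\[
\Omega=\Omega_h:=\{r\theta:\theta\in\Sp,\ 0\le r<h(\theta)\},\qquad h\in\mathcal D:=\{h\in C^\infty(\Sp):h>0\}.
\]
\end{Assum}

We give $\mathcal D$ the $C^\infty$ topology, so it is a Baire space. The results involve the constants
\begin{equation}\label{const}
\begin{gathered}
m=\frac2{p-1},\qquad\beta=N-2-2m,\qquad\ell=m(N-2-m),\qquad L=\ell^{\frac1{p-1}},\\
\kappa=\frac\beta2,\qquad\omega=\sqrt{N-2+\beta-\kappa^2}.
\end{gathered}
\end{equation}
The condition on $p$ says exactly that $0<\beta<1$. Note that $(p-1)\ell=N-2+\beta$. Let $U$ be the radial solution of $-\Delta U=U^p$ in $\R^N$ with $U(0)=1$. For a cut-off function $\chi$, set
\begin{equation}\label{force}
\mathcal P_\chi(\lambda,u):=\int_\Omega\Big[(\nabla u\cdot\nabla\chi)\nabla u-\Big(\frac12|\nabla u|^2-\frac{u^{p+1}}{p+1}-\frac{a\lambda}2u^2\Big)\nabla\chi\Big]dx\in\R^N.
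\end{equation}
The local Poho\v{z}aev identity for translations states that $\mathcal P_\chi(\lambda,u)=0$ if $u$ solves the equation classically near $\operatorname{supp}\chi$.

\begin{Def}
A \emph{singular solution} is a pair $(\lambda,u)$ with $\lambda>0$ and the following properties. There is a nonempty finite set $S\subset\Omega$ such that $u\in C^2(\overline\Omega\setminus S)$ solves \eqref{P} outside $S$, and for each $x_*\in S$,
\[
\lim_{x\to x_*}|x-x_*|^mu(x)=L,\qquad\mathcal P_\chi(\lambda,u)=0.
\]
Here $\chi\in C_c^\infty(\Omega)$ equals $1$ near $x_*$ and $0$ near $S\setminus\{x_*\}$. The condition does not depend on the choice of $\chi$.
\end{Def}

The first result holds for every $h\in\mathcal D$.

\begin{Thm}\label{T1}
Under Assumption \ref{A}, the following statements hold.
\begin{enumerate}
\item The set of all solutions is bounded in $\R\times(H^1\cap L^{p+1})(\Omega)$. The solutions are uniformly bounded in a fixed neighborhood of $\partial\Omega$.
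\item Let $(\lambda_n,u_n)$ be solutions with $\|u_n\|_\infty\to\infty$. Then a subsequence converges to a singular solution $(\lambda_*,u_*)$, in $\R\times H^1(\Omega)$ and in $C^1_{loc}(\overline\Omega\setminus S)$.
\item Let $x_*\in S$, let $x_n$ be a maximum point of $u_n$ in a small ball around $x_*$, and put $\varepsilon_n=u_n(x_n)^{-1/m}$. Then $\varepsilon_n^mu_n(x_n+\varepsilon_n\,\cdot)\to U$ in $C^2_{loc}(\R^N)$, and
\begin{equation}\label{neck}
\lim_{R\to\infty}\limsup_{n\to\infty}\sup_{R\varepsilon_n\le|x-x_n|\le1/R}\big||x-x_n|^mu_n(x)-L\big|=0.
\end{equation}
\item There is a connected set $\mathcal C\subset\R\times C(\overline\Omega)$, made of solutions and one pair with $u\equiv0$, on which $\|u\|_\infty$ is unbounded. In particular, a singular solution exists.
\end{enumerate}
\end{Thm}

Denote by $\mathcal Z$ the set of all limits $(\lambda_*,u_*)$ that arise in (2). Our main result is the following.

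\begin{Thm}\label{T2}
Let $N$ and $p$ be as in Assumption \ref{A}. There is a residual, hence dense, set of $h\in\mathcal D$ for which the following statements hold in $\Omega_h$.
\begin{enumerate}
\item The set $\mathcal Z$ is finite and nonempty, and each of its elements has exactly one singular point. In particular, solutions are bounded in $L^\infty(\Omega)$ when $\lambda$ stays away from finitely many values.
\item For each $(\lambda_*,u_*)\in\mathcal Z$ there are $A>0$ and $\vartheta\in\R$ with the following property. If solutions $(\lambda_n,u_n)$ converge to $(\lambda_*,u_*)$ in $\R\times H^1(\Omega)$ and $M_n=\|u_n\|_\infty$, then
\begin{equation}\label{rate}
\lambda_n=\lambda_*+M_n^{-\frac{(N-2)p-(N+2)}4}\Big[A\cos\Big(\frac\omega m\log M_n+\vartheta\Big)+o(1)\Big].
\end{equation}
\item For at least one $(\lambda_*,u_*)\in\mathcal Z$, problem $(P_{\lambda_*})$ has infinitely many solutions. For $\lambda\ne\lambda_*$ close to $\lambda_*$, problem \eqref{P} has at least
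\[
\frac{\omega}{\pi\kappa}\log\frac1{|\lambda-\lambda_*|}-C
\]
solutions.
\end{enumerate}
\end{Thm}

\begin{Rem}
\begin{enumerate}
\item In dimension three, the theorems cover every supercritical exponent. For $N\ge4$, the range $\frac{N+1}{N-3}\le p<p_{JL}$ is not treated.
\item The uniformly convex domains form an open subset of $\mathcal D$. So Theorem \ref{T2} also holds for a generic uniformly convex domain.
\item We do not prove Theorem \ref{T2} for every $h$. It is proved for each domain in which all elements of $\mathcal Z$ are nondegenerate in the sense of Definition \ref{ND}, and this property is shown to be generic.
\end{enumerate}
\end{Rem}

\begin{Rem}
The ideas come from the following sources.
\begin{enumerate}
\item The plan is the one used by Gao and Ma \cite{GM} for $-\Delta u=u^{2^*-1}+\varepsilon u^{q-1}$, after Han \cite{H}, Rey \cite{R}, Grossi \cite{G}, and Cao, Luo and Peng \cite{CLP}. One finds the inner and outer profiles by blow-up. One then studies the normalized difference of two solutions, and controls its translation and dilation modes by local Poho\v{z}aev identities. Here the outer profile is a singular solution instead of a Green's function, and we subtract it from a regular solution. The local Poho\v{z}aev identity still controls the translation modes. The dilation mode oscillates, and this produces \eqref{rate}.
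\item The monotonicity formula, the small energy estimate and the resulting interior compactness theory go back to Pacard \cite{P1,P2}. We prove the versions we need, up to the boundary. The limit profiles are identified by theorems of Bidaut-V\'eron and V\'eron \cite{BV} and of Zou \cite{Z}.
\item Transversality with respect to the domain is a classical method; see \cite{ST}. Li and Wang \cite{LW} used a count of indices at singular points to prove generic regularity of minimal hypersurfaces. In our count, each singular point lowers the index by one and the parameter $\lambda$ raises it by one.
\end{enumerate}
\end{Rem}

Section \ref{S2} contains the proof of Theorem \ref{T1}. Section \ref{S3} derives \eqref{rate} near a nondegenerate singular solution. Section \ref{S4} shows that nondegeneracy is generic, and Section \ref{S5} completes the proof of Theorem \ref{T2}. The results quoted from the literature are stated in the Appendix.

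\begin{Not}
The letters $C,c$ denote positive constants that may change. The outer unit normal is $\nu$, and $\mathcal H^s$ is the Hausdorff measure. For a function $w(t,\theta)$ on a cylinder, $\|w(t)\|$ is the norm of $w(t,\cdot)$ in $L^2(\Sp)$.
\end{Not}

\section{Asymptotic behavior}\label{S2}

In this section the constants depend only on $N$, $p$ and $\Omega$.

\subsection{Energy estimates}

\begin{Lem}\label{energy}
Every solution satisfies
\[
\lambda+\int_\Omega(|\nabla u|^2+u^{p+1})+\int_{\partial\Omega}|\nabla u|^2\le C.
\]
Moreover, $\|u\|_{L^{p+1}}\to0$ as $\lambda\to0$.
\end{Lem}

\begin{proof}
The function $u-b\lambda$ is positive and vanishes on $\partial\Omega$. Let $\lambda_1$ be the first Dirichlet eigenvalue. Testing with the first eigenfunction gives $\lambda<\lambda_1$ if $a=1$, and $\lambda^{p-1}\le\lambda_1$ if $b=1$. The Poho\v{z}aev identity for $u-b\lambda$ gives
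\begin{equation}\label{poho}
\frac12\int_{\partial\Omega}|\nabla u|^2\,x\cdot\nu+\Big(\frac{N-2}2-\frac N{p+1}\Big)\int_\Omega u^{p+1}\le a\lambda\int_\Omega u^2+\frac{N-2}2\,b\lambda\int_\Omega u^p.
\end{equation}
The bracket is positive, and $x\cdot\nu\ge c$. By H\"older's inequality, $\|u\|_{L^{p+1}}^{p-1}\le C\lambda$ if $a=1$, and $\|u\|_{L^{p+1}}\le C\lambda$ if $b=1$. Then \eqref{poho} bounds the boundary integral. Testing the equation with $u-b\lambda$ bounds $\int_\Omega|\nabla u|^2$.
\end{proof}

For a center $x\in\overline\Omega$, put $v(t,\theta)=e^{mt}u(x+e^t\theta)$. Where it is defined, $v$ satisfies
\begin{equation}\label{EF}
v_{tt}+\beta v_t+\Delta_\theta v-\ell v+v^p+a\lambda e^{2t}v=0.
\end{equation}
We use three scale invariant quantities. The integrals are restricted to the domain of definition.
\begin{gather*}
E(x,r)=\int_{\{t=\log r\}}\Big(\frac12|\nabla_\theta v|^2-\frac12v_t^2+\frac\ell2v^2-\frac{v^{p+1}}{p+1}\Big)d\theta,\\
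D(x,r)=\int_{\{t<\log r\}}v_t^2\,dt\,d\theta,\qquad\Theta(x,r)=r^{-\beta}\int_{\Omega\cap B_r(x)}u^{p+1}.
\end{gather*}
A subscript indicates the function when necessary. Let $R_0=2\operatorname{diam}\Omega$.

\begin{Lem}\label{mono}
For every solution and every $x\in\overline\Omega$, we have $D(x,R_0)\le C$ and
\begin{align}
|E(x,r)-\beta D(x,r)|&\le Cr^{1-\beta},&&r\le R_0,\label{ED}\\
\Theta(x,r)&\le C\big(D(x,2r)+r^{1-\beta}\big)^{1/2},&&r\le R_0/2.\label{TD}
\end{align}
In \eqref{ED} we omit the at most countably many radii for which $\partial B_r(x)\cap\partial\Omega$ has positive area.
\end{Lem}

\begin{proof}
Let $\Gamma_r$ be the image of $\partial\Omega\cap B_r(x)$ in the cylinder. Since $u$ is bounded on $\partial\Omega$ and $\beta<1$, Lemma \ref{energy} gives
\begin{equation}\label{lateral}
\int_{\Gamma_r}(|\nabla v|^2+v^2+v^{p+1})\le C\int_{\partial\Omega\cap B_r(x)}\big(|y-x|^{1-\beta}|\nabla u|^2+|y-x|^{-1-\beta}\big)dS_y\le Cr^{1-\beta}.
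\end{equation}
By \eqref{EF}, the vector field
\[
v_t\nabla v-\Big(\frac12|\nabla v|^2+\frac\ell2v^2-\frac{v^{p+1}}{p+1}\Big)\partial_t
\]
has divergence $-\beta v_t^2-a\lambda e^{2t}vv_t$. Its flux through $\{t=\log r\}$ is $-E(x,r)$, which tends to $0$ as $r\to0$. Also,
\[
\int_{\{t<\log r\}}e^{4t}v^2=\int_{\Omega\cap B_r(x)}|y-x|^{2-\beta}u^2\le Cr^{2-\beta}.
\]
The divergence theorem therefore yields
\[
|E(x,r)-\beta D(x,r)|\le Cr^{1-\beta}+Cr^{1-\beta/2}D(x,r)^{1/2}.
\]
Since $E(x,R_0)=0$, we get $D(x,R_0)\le C$, and then \eqref{ED}.

Next, let $\zeta(t)$ be a cut-off that equals $1$ on $[\log r-1,\log r]$ and is supported in $(\log r-2,\log2r)$. Multiply \eqref{EF} by $\zeta^2v$ and use \eqref{lateral}. This gives
\[
\frac{p-1}{p+1}\int\zeta^2v^{p+1}\le2\int\zeta^2E(x,e^t)\,dt+2\int\zeta^2v_t^2-\int(\beta\zeta-2\zeta')\zeta vv_t+Cr^{1-\beta}.
\]
Put $I=\int\zeta^2v^{p+1}$ and $\delta=D(x,2r)+r^{1-\beta}\le C$. By \eqref{ED} and H\"older's inequality, $I\le C\delta+C\delta^{1/2}I^{1/(p+1)}$. Hence $I\le C\delta^{1/2}$. So the integral of $u^{p+1}$ over $\{r/e<|y-x|<r\}$ is at most $Cr^\beta\delta^{1/2}$. Summing over the radii $e^{-j}r$ proves \eqref{TD}, because $\beta>0$.
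\end{proof}

Testing the equation with $\eta^2(u-b\lambda)$, where $\eta$ is a cut-off, we also find
\begin{equation}\label{cacc}
r^{-\beta}\int_{\Omega\cap B_{r/2}(x)}\big(|\nabla u|^2+r^{-2}u^2\big)\le C\Theta(x,r)^{\frac2{p+1}}\le C.
\end{equation}

\begin{Lem}\label{ereg}
There are $\Theta_0,r_0>0$ with the following property. If $x\in\overline\Omega$, $r\le r_0$ and $\Theta(x,r)\le\Theta_0$, then $u\le Cr^{-m}$ in $\Omega\cap B_{r/16}(x)$.
\end{Lem}

\begin{proof}
Let $y\in\overline\Omega\cap\overline B_{r/8}(x)$. Average \eqref{ED} at the center $y$ over the radii in $(r/8,r/4)$ and use \eqref{cacc}. We obtain $D(y,r/8)\le C(\Theta_0^{2/(p+1)}+r_0^{1-\beta})$. By \eqref{TD}, $\Theta(y,s)\le\Theta_1$ for all $s\le r/16$, where $\Theta_1\to0$ as $\Theta_0,r_0\to0$.

Now let $y$ maximize $(r/8-|y-x|)^mu(y)$. It suffices to show that the maximum is at most $2^m$. Suppose not. Then $s=u(y)^{-1/m}<\frac12(r/8-|y-x|)$. The function $\tilde u=s^mu(y+s\,\cdot)$ satisfies $\tilde u(0)=1$, and $\tilde u\le2^m$ in $B_1$. Extend $\tilde u-s^mb\lambda$ by zero outside the rescaled domain. The extension is nonnegative, its Laplacian is at least $-C$ in $B_1$, and its value at $0$ is at least $1/2$ if $r_0$ is small. The mean value inequality gives $\Theta(y,s)\ge c$. This is impossible when $\Theta_1<c$.
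\end{proof}

\subsection{Limits of rescaled solutions}

Let $(\lambda_n,u_n)$ be solutions, extended by $b\lambda_n$ outside $\Omega$. We consider
\[
\tilde u_n=r_n^mu_n(y_n+r_n\,\cdot),\qquad y_n\in\overline\Omega,
\]
where either $r_n\to0$, or $r_n=1$ and $y_n=0$. By \eqref{TD} and \eqref{cacc}, the following holds along a subsequence. The rescaled domains converge to $\widetilde\Omega$, which is $\R^N$, a half-space or $\Omega$. The functions $\tilde u_n$ converge to some $\tilde u$, weakly in $H^1_{loc}$ and strongly in $L^p_{loc}$. The measures $\tilde u_n^{p+1}dx$ on the rescaled domains converge to a Radon measure $\mathfrak m$.

We call $\tilde u$ a \emph{limit}. It is a weak solution of the limit problem. If $r_n\to0$, this problem is $-\Delta\tilde u=\tilde u^p$ with zero boundary values. Define the closed set
\[
\Sigma=\{x:\ \mathfrak m(\overline B_r(x))\ge\Theta_0r^\beta\ \text{ for all }r\le r_0\}.
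\]

\begin{Lem}\label{limit}
We have $\mathcal H^1(\Sigma)=0$. Outside $\Sigma$, the convergence is locally in $C^1$ up to the boundary. If
\begin{equation}\label{small}
|y-x|^m\tilde u(y)+|y-x|^{m+1}|\nabla\tilde u(y)|\to0\quad\text{as }y\to x,
\end{equation}
then $x\notin\Sigma$. In particular, $\Sigma$ is exactly the set of points near which $\tilde u$ is unbounded.
\end{Lem}

\begin{proof}
By the Vitali covering lemma, $\mathcal H^\beta$ is locally finite on $\Sigma$. So $\mathcal H^1(\Sigma)=0$. Lemma \ref{ereg} and elliptic estimates give the convergence outside $\Sigma$.

Assume \eqref{small}, and take points $x_n\to x$ in the closures of the rescaled domains. Since $\mathcal H^1(\Sigma)=0$, almost every sphere $\partial B_r(x)$ misses $\Sigma$. Near such a sphere the convergence is in $C^1$. Hence $\limsup_n|E_{\tilde u_n}(x_n,r)|$ tends to zero as $r\to0$ through these radii. By \eqref{ED} and \eqref{TD}, so does $\limsup_n\Theta_{\tilde u_n}(x_n,r/2)$. Thus $x\notin\Sigma$.

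Finally, if the weak solution $\tilde u$ is bounded near $x$, then it is $C^1$ up to the boundary there, and \eqref{small} holds.
\end{proof}

\begin{Lem}\label{bdry}
The solutions are uniformly bounded in a fixed neighborhood of $\partial\Omega$.
\end{Lem}

\begin{proof}
Otherwise, by Lemma \ref{ereg}, there are solutions $u_n$, points $y_n\in\partial\Omega$ and radii $r_n\to0$ with $\Theta_{u_n}(y_n,r_n)>\Theta_0$. The corresponding limit $\tilde u$ is defined in a half-space. The integral of $|\nabla\tilde u_n|^2$ over the rescaled boundary equals
\[
r_n^{1-\beta}\int_{\partial\Omega}|\nabla u_n|^2,
\]
which tends to zero. So $\tilde u$ and $\nabla\tilde u$ vanish on $\partial\widetilde\Omega\setminus\Sigma$. Since $\tilde u$ is nonnegative and superharmonic, Hopf's lemma gives $\tilde u\equiv0$. By Lemma \ref{limit}, $\Sigma$ is empty and $\Theta_{u_n}(y_n,r_n)\to0$. This is a contradiction.
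\end{proof}

\begin{Lem}\label{cone}
Let $\tilde u$ be a limit.
\begin{enumerate}
\item Suppose that $\widetilde\Omega=\R^N$ and that $\tilde u$ is homogeneous of degree $-m$. Then $\Sigma\subset\{0\}$, and $\tilde u$ is $0$ or $L|y|^{-m}$.
\item If $x\in\widetilde\Omega$, then $s^m\tilde u(x+s\,\cdot)$ converges in $C^1_{loc}(\R^N\setminus\{0\})$ to $0$ or to $L|y|^{-m}$ as $s\to0$. If $\widetilde\Omega=\R^N$, the same is true as $s\to\infty$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) By Lemma \ref{limit}, $\Sigma$ is invariant under dilations and has zero length. So $\Sigma\subset\{0\}$. Hence $\tilde u=|y|^{-m}\phi(y/|y|)$, where $\phi\ge0$ is a classical solution of $-\Delta_\theta\phi+\ell\phi=\phi^p$. Since $(p-1)\ell=N-2+\beta<N-1$, Lemma \ref{BVV} gives $\phi\equiv0$ or $\phi\equiv L$.

(2) Let $s_j\to0$ or $s_j\to\infty$, and put $\hat u_j=s_j^m\tilde u(x+s_j\,\cdot)$. Let $y^j$ be points of a fixed compact subset of $\R^N\setminus\{0\}$ with $x+s_jy^j\notin\Sigma$. Choose $n_j$ so large that $r_{n_j}s_j\to0$ and the functions $\check u_j=s_j^m\tilde u_{n_j}(x+s_j\,\cdot)$ have the following properties: their domains exhaust $\R^N$, and
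\[
\check u_j-\hat u_j\to0\ \text{ in }L^1_{loc}(\R^N),\qquad|\check u_j(y^j)-\hat u_j(y^j)|\le1.
\]
A subsequence of $\check u_j$ has a limit in the sense defined above. By Lemma \ref{mono} and lower semicontinuity,
\[
\int_{\widetilde\Omega}|y-x|^{-\beta-2}\big|(y-x)\cdot\nabla\tilde u+m\tilde u\big|^2dy<\infty.
\]
This integral is scale invariant, so $y\cdot\nabla\hat u_j+m\hat u_j\to0$ in $L^2_{loc}(\R^N\setminus\{0\})$. The limit of $\check u_j$ is therefore homogeneous. By (1), $\check u_j(y^j)$ is bounded along the subsequence, and so is $\hat u_j(y^j)$.

The points $y^j$ were arbitrary. Hence, for large $j$, $\hat u_j$ is uniformly bounded on each compact subset of $\R^N\setminus\{0\}$. Elliptic estimates and (1) show that a subsequence converges in $C^1_{loc}$ to $0$ or to $L|y|^{-m}$. By continuity in $s$, the alternative does not depend on the sequence.
\end{proof}

\subsection{Blow-up points and profile}

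\begin{proof}[Proof of Theorem \ref{T1}]
Statement (1) is contained in Lemmas \ref{energy} and \ref{bdry}.

\textbf{Step 1.} We prove (2). Take $r_n=1$ and $y_n=0$, and call the limit $(\lambda_*,u_*)$. The set $S:=\Sigma$ is nonempty because $\|u_n\|_\infty\to\infty$. It is a compact subset of $\Omega$ by Lemma \ref{bdry}. Its points are isolated by Lemma \ref{cone}(2), so it is finite. At a point of $S$, the alternative $0$ in Lemma \ref{cone}(2) is excluded by Lemma \ref{limit}.

The identity $\mathcal P_\chi(\lambda_n,u_n)=0$ passes to the limit, since $\nabla\chi$ vanishes near $S$. As $u_*\not\equiv0$, Lemma \ref{energy} gives $\lambda_*>0$. So $(\lambda_*,u_*)$ is a singular solution. The convergence is strong in $H^1$ by \eqref{cacc}.

\textbf{Step 2.} We prove (3). Clearly $x_n\to x_*$ and $\varepsilon_n\to0$. Along a subsequence, $\varepsilon_n^mu_n(x_n+\varepsilon_n\,\cdot)$ converges in $C^2_{loc}$ to an entire solution $\widetilde U$ with $0<\widetilde U\le\widetilde U(0)=1$. By \eqref{ED}, $E_{\widetilde U}(0,R)=\beta D_{\widetilde U}(0,R)$. This quantity is positive and nondecreasing in $R$. So Lemma \ref{cone}(2) gives $|y|^m\widetilde U(y)\to L$ at infinity. By Lemma \ref{Zou}, $\widetilde U$ is radial about some point. A positive radial solution is strictly decreasing, so this point is $0$ and $\widetilde U=U$.

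Let $E_*=|\Sp|(\frac12-\frac1{p+1})L^{p+1}>0$ be the value of $E$ for $L|y|^{-m}$. Then
\[
\lim_{R\to\infty}E_U(0,R)=E_*=\lim_{r\to0}E_{u_*}(x_*,r).
\]
Take any $r_n\to0$ with $r_n/\varepsilon_n\to\infty$. For fixed $s,R,r>0$ and large $n$,
\[
D_{u_n}(x_n,R\varepsilon_n)\le D_{u_n}(x_n,sr_n)\le D_{u_n}(x_n,r).
\]
Apply \eqref{ED}, let $n\to\infty$, and then let $R\to\infty$ and $r\to0$. We find $\beta D_{u_n}(x_n,sr_n)\to E_*$ for every $s>0$. Therefore every limit of $r_n^mu_n(x_n+r_n\,\cdot)$ is homogeneous. By Lemma \ref{cone}(1), the convergence is in $C^1_{loc}(\R^N\setminus\{0\})$. By \eqref{ED}, the limit has $E=E_*$, so it is $L|y|^{-m}$. This proves \eqref{neck}.

\textbf{Step 3.} We prove (4), using Lemma \ref{Rab}. Let $a=1$. By \eqref{poho}, $\lambda>0$ on the branch of positive solutions issuing from $(\lambda_1,0)$. Also $\lambda\le\lambda_1$ there. So $\|u\|_\infty$ is unbounded on the branch.

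Let $b=1$. Let $\mathcal C$ be the image of the branch of \eqref{JL} under $\lambda=\mu^{1/(p-1)}$, $u=\lambda(1+w)$. Since $\mu$ is bounded, there is a sequence on the branch with $\|w_n\|_\infty\to\infty$. Suppose that $\|u_n\|_\infty$ is bounded. Then $\lambda_n\to0$. By Lemma \ref{energy}, $u_n^{p-1}\to0$ in every $L^q$ with $q<\infty$. The equation $-\Delta w_n=u_n^{p-1}(1+w_n)$ now gives $\|w_n\|_\infty\le o(1)(1+\|w_n\|_\infty)$, a contradiction.
\end{proof}

\section{Blow-up rate}\label{S3}

\subsection{Estimates on the cylinder}

The linearization of \eqref{EF} at $v=L$, with $\lambda=0$, is
\[
\mathcal Aw=w_{tt}+\beta w_t+\Delta_\theta w+(N-2+\beta)w.
\]
On spherical harmonics of degree $j$, its characteristic roots solve
\begin{equation}\label{roots}
\sigma^2+\beta\sigma+N-2+\beta=j(j+N-2).
\end{equation}
They are $-\kappa\pm i\omega$ for $j=0$, and $-1$ and $1-\beta$ for $j=1$. For $j\ge2$ they are real and lie outside $[-1,1-\beta]$.

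Write $w=w_0+w^\perp$, where $w_0(t)$ is the spherical mean. Define the complex \emph{amplitude}
\[
z_w(t)=e^{(\kappa-i\omega)t}\Big(w_0-\frac i\omega(w_0'+\kappa w_0)\Big),\qquad\text{so that}\qquad w_0=\operatorname{Re}\big(z_we^{(-\kappa+i\omega)t}\big).
\]
For $\alpha>0$, let $G_\alpha(t)=e^{-\alpha t}$ if $t\ge0$, and $G_\alpha(t)=e^{(1-\beta)t}$ if $t\le0$.

\begin{Lem}\label{cyl}
Let $\mathcal Aw=f$ on $[T_1,T_2]\times\Sp$. Then
\begin{gather}
z_w'(t)=-\frac i\omega e^{(\kappa-i\omega)t}f_0(t),\label{z}\\
\|w^\perp(t)\|\le\sum_{j=1}^2G_1(t-T_j)\|w(T_j)\|+\int_{T_1}^{T_2}G_1(t-s)\|f(s)\|\,ds.\label{perp}
\end{gather}
Moreover, with $C=C(N,p)$,
\begin{equation}\label{full}
\begin{aligned}
\|w(t)\|\le{}&CG_\kappa(t-T_1)\big(\|w(T_1)\|+\|w_t(T_1)\|\big)+G_\kappa(t-T_2)\|w(T_2)\|\\
&+C\int_{T_1}^{T_2}G_\kappa(t-s)\|f(s)\|\,ds.
\end{aligned}
\end{equation}
\end{Lem}

\begin{proof}
Formula \eqref{z} follows from $(e^{\kappa t}w_0)''+\omega^2e^{\kappa t}w_0=e^{\kappa t}f_0$. Put $y=\|w^\perp\|$. The first positive eigenvalue of $-\Delta_\theta$ is $N-1$. So, where $y>0$,
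\[
y''+\beta y'-(1-\beta)y\ge-\|f\|.
\]
The operator $-\partial_t^2-\beta\partial_t+1-\beta$ has the fundamental solution $G_1/(2-\beta)$. The maximum principle gives \eqref{perp}. Integrating \eqref{z} from $T_1$ and using $G_1\le G_\kappa$, we obtain \eqref{full}.
\end{proof}

We fix $\tau=\frac12\min\{\kappa,1-\beta\}$. Note that $\tau\le m$.

\begin{Lem}\label{decay}
There is $\delta_0>0$ with the following property. Let $-\infty\le T_1<T_2\le0$, and let $v$ solve \eqref{EF} on $(T_1,T_2)\times\Sp$ with $|v-L|\le\delta_0$. Then
\[
|v-L|\le C\big(e^{-\tau(t-T_1)}+e^{\tau(t-T_2)}\big),
\]
where $C$ depends only on $N$, $p$ and a bound for $\lambda$.
\end{Lem}

\begin{proof}
It suffices to treat finite $T_1$. After shortening the interval by $1$ at each end, we may assume that $v_t$ is bounded. Let $g(t)$ denote the sum of the two exponentials. Then $G_\kappa*g\le Cg$, and $e^{2t}\le g(t)$ on the interval. The function $w=v-L$ satisfies $|\mathcal Aw|\le C\delta_0|w|+Ce^{2t}$. By \eqref{full}, the number $Q=\sup\|w(t)\|/g(t)$ satisfies $Q\le C+C\delta_0Q$. So $Q\le C$ if $\delta_0$ is small. Interior estimates give the pointwise bound.
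\end{proof}

We also need the amplitude of the inner profile. The function $V(t)=e^{mt}U(e^t)$ tends to $L$ as $t\to\infty$. The convergence is exponential, since $L$ is a stable focus of the autonomous equation. We have $\mathcal A(V-L)=O(|V-L|^2)$, so \eqref{z} gives $|z_{V-L}'|\le C|V-L|\,|z_{V-L}|$. Also $z_{V-L}$ never vanishes, because $V\not\equiv L$. Therefore
\begin{equation}\label{zU}
z_\infty:=\lim_{t\to\infty}z_{V-L}(t)\quad\text{exists, and}\quad z_\infty\ne0.
\end{equation}

\subsection{The linearized problem}

Let $(\lambda,u)$ be a singular solution, and put $\mathcal L=-\Delta-pu^{p-1}-a\lambda$. Let $\mathcal P_\chi'(\mu,\varphi)$ be the derivative of \eqref{force} at $(\lambda,u)$ in the direction $(\mu,\varphi)$. Integrating by parts and using $\mathcal L\nabla u=0$, we get
\begin{equation}\label{dP}
\mathcal P_\chi'(0,\varphi)=-\int_\Omega\varphi\,\big(\Delta\chi\,\nabla u+2D^2u\,\nabla\chi\big)=\int_{\Omega\setminus S}\varphi\,\mathcal L(\chi\nabla u).
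\end{equation}
A small translation of $u$ amounts to a change of $\chi$, so it does not change $\mathcal P_\chi$. Hence
\begin{equation}\label{dP0}
\mathcal P_\chi'(0,\partial_ju)=0,\qquad j=1,\dots,N.
\end{equation}

\begin{Def}\label{ND}
Suppose that $S=\{x_*\}$. A \emph{Jacobi field} is a triple $(\varphi,\mu,\eta)\in C^2(\overline\Omega\setminus S)\times\R\times\R^N$ such that
\[
\mathcal L\varphi=a\mu u\ \text{ in }\Omega\setminus S,\qquad\varphi=b\mu\ \text{ on }\partial\Omega,\qquad\mathcal P_\chi'(\mu,\varphi)=0,
\]
and such that
\[
W(t,\theta):=e^{mt}(\varphi+\eta\cdot\nabla u)(x_*+e^t\theta)=O(e^{-\kappa t})\quad\text{as }t\to-\infty.
\]
It is \emph{tame} if $W=O(e^{\sigma t})$ for some $\sigma>0$. A singular solution is \emph{nondegenerate} if it has exactly one singular point and no nonzero tame Jacobi field.
\end{Def}

\begin{Lem}\label{jac}
Let $(\lambda,u)$ be nondegenerate.
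\begin{enumerate}
\item For every Jacobi field, the limit $z=\lim_{t\to-\infty}z_W(t)$ exists. If $z=0$, the field is zero.
\item There is a nonzero $\R$-linear map $\Lambda:\mathbb C\to\R$ such that $\mu=\Lambda(z)$ for every Jacobi field.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) By Lemma \ref{decay}, $\mathcal AW=O(e^{\tau t}|W|+e^{2t})$. Suppose that $W=O(e^{\sigma t})$ with $-\kappa\le\sigma\le0$. Then $\mathcal AW=O(e^{(\sigma+\tau)t})$. Let $T_1\to-\infty$ in \eqref{perp}, and use interior estimates and \eqref{z}. We find that $z$ exists and
\begin{equation}\label{Wexp}
|W^\perp|+|W_t^\perp|=O(e^{(\sigma+\tau)t}),\qquad z_W(t)=z+O(e^{(\kappa+\sigma+\tau)t}).
\end{equation}
If $z=0$, this gives $W=O(e^{(\sigma+\tau)t})$. Starting from $\sigma=-\kappa$, we reach a positive exponent in finitely many steps. So the field is tame, and hence zero.

(2) By (1), $\mu$ is a linear function of $z$ on the real subspace of $\mathbb C$ formed by the amplitudes of Jacobi fields. If this subspace is proper, any nonzero linear extension will do. It remains to exclude the case in which there are two Jacobi fields $(\varphi_1,0,\eta_1)$ and $(\varphi_2,0,\eta_2)$ with amplitudes $1$ and $i$.

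For solutions of $\mathcal L\varphi=\mathcal L\psi=0$ in $\Omega\setminus S$, the quantity
\[
[\varphi,\psi]=\int_{\partial B_r(x_*)}(\varphi\,\partial_r\psi-\psi\,\partial_r\varphi)
\]
does not depend on the small radius $r$. The boundary condition gives $[\varphi_1,\varphi_2]=0$. By \eqref{dP} and Green's formula, $[\varphi,\partial_ju]$ is the $j$-th component of $\mathcal P_\chi'(0,\varphi)$. So $[\varphi_1,\partial_ju]=[\varphi_2,\partial_ju]=0$, and $[\partial_lu,\partial_ju]=0$ by \eqref{dP0}. It follows that
\[
0=[\varphi_1+\eta_1\cdot\nabla u,\ \varphi_2+\eta_2\cdot\nabla u]=e^{\beta t}\int_{\Sp}(W_1\,\partial_tW_2-W_2\,\partial_tW_1)\,d\theta.
\]
By \eqref{Wexp} with $\sigma=-\kappa$, the leading terms of $W_1$ and $W_2$ are $e^{-\kappa t}\cos\omega t$ and $-e^{-\kappa t}\sin\omega t$, and the same expansions hold after differentiation in $t$. So the right-hand side tends to $-\omega|\Sp|$ as $t\to-\infty$. This is a contradiction.
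\end{proof}

\subsection{The exact rate}

\begin{Prop}\label{Prate}
Let $(\lambda_*,u_*)$ be a nondegenerate singular solution with singular point $x_*$. Let the solutions $(\lambda_n,u_n)$ converge to it in $\R\times H^1(\Omega)$, and put $\varepsilon_n=\|u_n\|_\infty^{-1/m}$. Then $u_n-u_*=O(\varepsilon_n^\kappa)$ on compact subsets of $\overline\Omega\setminus\{x_*\}$, and
\begin{equation}\label{rate2}
\lambda_n-\lambda_*=\Lambda\big(z_\infty\,\varepsilon_n^{\kappa-i\omega}\big)+o(\varepsilon_n^\kappa).
\end{equation}
\end{Prop}

\begin{proof}
It suffices to show that every subsequence has a further subsequence along which the claims hold. Theorem \ref{T1} applies, with $x_n$ a global maximum point of $u_n$. Put $t_n=\log\varepsilon_n$ and
\[
v_n=e^{mt}u_n(x_n+e^t\theta),\qquad v_*=e^{mt}u_*(x_*+e^t\theta),\qquad w_n=v_n-v_*.
\]

\textbf{Step 1.} We estimate $w_n$. By \eqref{neck} and Lemma \ref{decay}, there is $R_1$ such that, for large $n$ and $t\in[t_n+R_1,-R_1]$,
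\[
|v_n-L|+|v_*-L|\le Cg_n(t),\qquad g_n(t):=e^{-\tau(t-t_n)}+e^{\tau t}.
\]
Subtracting the equations for $v_n$ and $v_*$ gives
\begin{equation}\label{Aw}
|\mathcal Aw_n|\le C_1g_n|w_n|+C_1|\lambda_n-\lambda_*|e^{2t}.
\end{equation}
Let $R\ge R_1$, $T_1=t_n+R$, $T_2=-R$, and
\[
d_n=\varepsilon_n^\kappa+|\lambda_n-\lambda_*|+|x_n-x_*|+\sup\big\{|u_n(x)-u_*(x)|:\ x\in\Omega,\ |x-x_*|\ge\tfrac12e^{-R}\big\}.
\]
Then $d_n\to0$ and $\|w_n(T_2)\|\le C_Rd_n$. Both $w_n$ and $\partial_tw_n$ are bounded at $T_1$. Put $Q_n=\max_{[T_1,T_2]}e^{\kappa t}\|w_n(t)\|$. Since $e^{\kappa t}G_\kappa(t-s)\le e^{\kappa s}$, estimates \eqref{full} and \eqref{Aw} give
\[
Q_n\le C_Rd_n+CC_1Q_n\int_{T_1}^{T_2}g_n\le C_Rd_n+C'e^{-\tau R}Q_n,
\]
where $C'$ does not depend on $R$. Fix $R$ with $C'e^{-\tau R}\le\frac12$. Then
\begin{equation}\label{wn}
\|w_n(t)\|\le Cd_ne^{-\kappa t},\qquad t_n+R\le t\le-R.
\end{equation}

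\textbf{Step 2.} We pass to the limit. Put $\varphi_n=(u_n-u_*)/d_n$. For $y=e^t\theta$,
\begin{equation}\label{link}
e^{-mt}\,\frac{w_n(t,\theta)}{d_n}=\varphi_n(x_n+y)+\frac{u_*(x_n+y)-u_*(x_*+y)}{d_n}.
\end{equation}
By \eqref{Aw}, \eqref{wn} and interior estimates, $w_n/d_n$ is locally bounded on $\{t<-R\}$. By \eqref{link} and the definition of $d_n$, the functions $\varphi_n$ are locally bounded in $\overline\Omega\setminus\{x_*\}$. They satisfy linear equations with locally bounded coefficients, and they are constant on $\partial\Omega$. So, along a subsequence,
\[
\varphi_n\to\varphi\ \text{ in }C^1_{loc}(\overline\Omega\setminus\{x_*\}),\qquad\frac{\lambda_n-\lambda_*}{d_n}\to\mu,\qquad\frac{x_n-x_*}{d_n}\to\eta,\qquad\frac{\varepsilon_n^{\kappa-i\omega}}{d_n}\to\gamma\in\mathbb C.
\]
The limit satisfies $\mathcal L\varphi=a\mu u_*$, and $\varphi=b\mu$ on $\partial\Omega$. Divide the difference of the local Poho\v{z}aev identities $\mathcal P_\chi(\lambda_n,u_n)=0$ and $\mathcal P_\chi(\lambda_*,u_*)=0$ by $d_n$. In the limit we get $\mathcal P_\chi'(\mu,\varphi)=0$. By \eqref{link}, $w_n/d_n$ converges in $C^1_{loc}$ to the function $W$ of Definition \ref{ND}. By \eqref{wn}, $W=O(e^{-\kappa t})$. Thus $(\varphi,\mu,\eta)$ is a Jacobi field.

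\textbf{Step 3.} We compute its amplitude $z$. Fix $R'\ge R$ and $t<-R$. By \eqref{z}, \eqref{Aw} and \eqref{wn},
\[
|z_{w_n}(t)-z_{w_n}(t_n+R')|\le Cd_n\big(e^{-\tau R'}+e^{\tau t}\big).
\]
By Theorem \ref{T1}(3), $w_n(t_n+\cdot)\to V-L$ in $C^1_{loc}$. Hence
\[
z_{w_n}(t_n+R')=\varepsilon_n^{\kappa-i\omega}\big(z_{V-L}(R')+o(1)\big).
\]
Divide by $d_n$, let $n\to\infty$, and then let $R'\to\infty$ and $t\to-\infty$. The result is $z=z_\infty\gamma$.

Suppose that $\gamma=0$. By Lemma \ref{jac}(1), $(\varphi,\mu,\eta)=0$. Then each of the four terms that make up $d_n$ is $o(d_n)$, which is absurd. So $\gamma\ne0$, that is, $d_n\le C\varepsilon_n^\kappa$. This proves the first claim. Lemma \ref{jac}(2) gives $\mu=\Lambda(z_\infty\gamma)$, and \eqref{rate2} follows.
\end{proof}

\section{Generic nondegeneracy}\label{S4}

This section is devoted to the following statement.

\begin{Thm}\label{generic}
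For $h$ in a residual subset of $\mathcal D$, every singular solution in $\Omega_h$ is nondegenerate.
\end{Thm}

\begin{proof}
In Steps 1--3 we fix $h_0\in\mathcal D$ and a singular solution $(\lambda_0,u_0)$ in $\Omega=\Omega_{h_0}$, with $S=\{x_1,\dots,x_k\}$.

\textbf{Step 1.} We write nearby singular solutions as zeros of a $C^1$ map. Let $\rho$ be smooth and positive on $\overline\Omega\setminus S$, with $\rho=|x-x_j|$ near $x_j$. Fix $q>N$, and set
\begin{equation}\label{XY}
Y=L^q(\Omega,\rho^{-N}dx),\qquad X=\{w:\ w,\ \rho|\nabla w|,\ \rho^2|D^2w|\in Y,\ \ w|_{\partial\Omega}=0\}.
\end{equation}
Near each $x_j$ these are the spaces $L^q$ and $W^{2,q}$ of a half-cylinder. In particular, $|w|+\rho|\nabla w|\le C\|w\|_X$.

For $j=1,\dots,k$, choose cut-offs $\chi_j$ and $\tilde\chi_j$ supported in disjoint small balls around the points $x_j$. We require $\chi_j=1$ near $x_j$, and $\tilde\chi_j=1$ near $\operatorname{supp}\chi_j$. Let $\chi_0$ be a smooth function that equals $1$ near $\partial\Omega$ and vanishes on these balls and near the origin. For $h$ close to $h_0$ in $C^2(\Sp)$ and small $\xi=(\xi_1,\dots,\xi_k)\in\R^{Nk}$, the map
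\[
\Phi(x)=x+\chi_0(x)\Big(\frac{h(x/|x|)}{h_0(x/|x|)}-1\Big)x+\sum_{j=1}^k\tilde\chi_j(x)\xi_j
\]
is a diffeomorphism from $\overline\Omega$ onto $\overline\Omega_h$. It is a translation near each $\operatorname{supp}\chi_j$. Let $\Delta_\Phi$ be the pull-back of the Laplacian. It equals $\Delta$ near $S$, and its coefficients depend smoothly on $(h,\xi)$ in the uniform norm.

For $\zeta=(w,\lambda,\xi)\in X\times\R\times\R^{Nk}$, put $\tilde u=u_0+\rho^{-m}w+b(\lambda-\lambda_0)$ and
\[
\mathcal F(h,\zeta)=\Big(\rho^{m+2}\big(-\Delta_\Phi\tilde u-|\tilde u|^p-a\lambda\tilde u\big),\ \big(\mathcal P_{\chi_j}(\lambda,\tilde u)\big)_{j=1}^k\Big)\in Y\times\R^{Nk}.
\]
Let $\zeta_0=(0,\lambda_0,0)$, so that $\mathcal F(h_0,\zeta_0)=0$. Note that $\rho^{m+2}|\tilde u|^p=|\rho^m\tilde u|^p$ and that $\rho^m\tilde u$ is bounded. It follows that $\mathcal F$ is $C^1$ near $(h_0,\zeta_0)$, with $h$ measured in $C^2$.

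The derivative of the first component with respect to $w$ is $Tw=\rho^{m+2}\mathcal L(\rho^{-m}w)$. Let $\iota(\sigma)$ be the index of $T:\rho^\sigma X\to\rho^\sigma Y$. Since $0<\beta<1$, the only roots of \eqref{roots} with real part in $[-\beta,0]$ are $-\kappa\pm i\omega$. By Lemma \ref{Fred},
\[
\iota(-\beta)-\iota(0)=2k.
\]
The functionals on $Y$ have the form
\begin{equation}\label{dual}
f\mapsto\int_\Omega\psi\,\rho^{-m-2}f\,dx,\qquad\rho^{m+\beta}\psi\in L^{q'}(\Omega,\rho^{-N}dx),
\end{equation}
because $N-2-m=m+\beta$. The operator $\mathcal L$ is symmetric. So, by elliptic regularity, the cokernel at the weight $0$ is the kernel at the weight $-\beta$ with exponent $q'$, and conversely. Hence $\iota(-\beta)=-\iota(0)$, and $\iota(0)=-k$. The map $\mathcal F$ has $1+Nk$ further unknowns and $Nk$ further equations. Therefore
\begin{equation}\label{index}
\operatorname{ind}\partial_\zeta\mathcal F=1-k.
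\end{equation}

\textbf{Step 2.} We show that the derivative of $\mathcal F$ at $(h_0,\zeta_0)$ maps the directions $(\dot h,w)\in C^\infty(\Sp)\times X$ onto $Y\times\R^{Nk}$. The image contains a closed subspace of finite codimension. So it suffices to show that a functional which annihilates the image is zero. Such a functional is given by $\psi$ as in \eqref{dual} and by vectors $c_1,\dots,c_k\in\R^N$. Put
\[
\hat\psi=\psi+\sum_{j=1}^k\chi_j\,c_j\cdot\nabla u_0.
\]
By \eqref{dP}, $\int_\Omega\hat\psi\,\mathcal L\varphi=0$ for all $\varphi\in W^{2,q}(\Omega)$ that vanish on $\partial\Omega$ and near $S$. By elliptic regularity, $\hat\psi\in C^2(\overline\Omega\setminus S)$, $\mathcal L\hat\psi=0$, and $\hat\psi=0$ on $\partial\Omega$.

Let $Z=\chi_0(\dot h/h_0)x$. Locally in $\Omega\setminus S$, the function $u_0\circ\Phi$ solves the pulled-back equation. Differentiating this fact gives
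\[
\partial_h\mathcal F(h_0,\zeta_0)\dot h=\big(-\rho^{m+2}\mathcal L(Z\cdot\nabla u_0),\,0\big).
\]
We have $\psi=\hat\psi$ on the support of $Z$. So Green's formula yields
\[
\int_{\partial\Omega}\frac{\dot h}{h_0}\,(x\cdot\nu)\,\partial_\nu u_0\,\partial_\nu\hat\psi=0\qquad\text{for all }\dot h\in C^\infty(\Sp).
\]
Here $x\cdot\nu>0$, and $\partial_\nu u_0<0$ by Hopf's lemma. Thus $\partial_\nu\hat\psi=0$ on $\partial\Omega$. By unique continuation, $\hat\psi=0$ in the connected set $\Omega\setminus S$.

Near $x_j$ we now have
\[
\rho^{m+\beta}\psi=-\rho^{m+\beta}\,c_j\cdot\nabla u_0=\rho^{\beta-1}\big(mL\,c_j\cdot\theta+o(1)\big),\qquad\theta=\frac{x-x_j}{|x-x_j|}.
\]
Since $\beta<1$, this is compatible with \eqref{dual} only if $c_j=0$. Hence $\psi=0$ as well.

\textbf{Step 3.} We apply Sard's theorem locally. By Step 2, there is a finite-dimensional space $H\subset C^\infty(\Sp)$ such that the derivative of $\mathcal F$ is onto in the directions $\dot h\in H$ and $\dot\zeta$. This remains true on a neighborhood of a small closed ball $\mathcal U$ around $(h_0,\zeta_0)$.

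Let $\Pi$ be a projection onto the finite-dimensional kernel of $\partial_\zeta\mathcal F(h_0,\zeta_0)$. Since this operator has closed range and $\mathcal F$ is $C^1$, we can shrink $\mathcal U$ so that any two zeros of $\mathcal F$ in $\mathcal U$ satisfy
\begin{equation}\label{proper}
\|\zeta-\zeta'\|\le C\big(\|h-h'\|_{C^2}+\|\Pi(\zeta-\zeta')\|\big).
\end{equation}
Let $\mathcal B$ be the set of $h\in\mathcal D$ for which $\mathcal F$ has a zero $(h,\zeta)\in\mathcal U$ where $\partial_\zeta\mathcal F$ is not onto. Surjectivity is an open condition, so \eqref{proper} shows that $\mathcal B$ is closed in $\mathcal D$.

Fix $h\in\mathcal D$. Consider the pairs $(\dot h,\zeta)$ with $\dot h\in H$ for which $(h+\dot h,\zeta)$ is a zero of $\mathcal F$ near $\mathcal U$. By \eqref{index}, they form a second countable $C^1$ manifold of dimension $\dim H+1-k\le\dim H$. The critical points of its projection to $H$ are exactly the zeros where $\partial_\zeta\mathcal F$ is not onto. By Sard's theorem, $\mathcal B\cap(h+H)$ has measure zero in $h+H$. Hence $\mathcal B$ has empty interior, and it is nowhere dense.

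\textbf{Step 4.} We reduce to countably many neighborhoods. For each $k$, let $\mathcal S_k$ be the set of all $(h,\lambda,x_1,\dots,x_k,u)$ such that $(\lambda,u)$ is a singular solution in $\Omega_h$ with singular points $x_1,\dots,x_k$. Represent $u$ by the continuous function $\operatorname{dist}(\cdot,S)^m(u-b\lambda)$, extended by $L$ on $S$ and by $0$ outside $\Omega_h$. Then $\mathcal S_k$ is a subspace of the separable metrizable space $\mathcal D\times\R\times\R^{Nk}\times C_0(\R^N)$.

Suppose that a sequence in $\mathcal S_k$ tends to the element fixed in Step 1. Let $\Phi_n$ correspond to $h_n$ and to the displacement of the singular points, and put
\[
w_n=\rho^m\big(u_n\circ\Phi_n-u_0-b(\lambda_n-\lambda_0)\big).
\]
Schauder estimates give $w_n\to0$ in $C^2_{loc}(\overline\Omega\setminus S)$. By uniform convergence, Lemma \ref{decay} applies at each singular point with $T_1=-\infty$ and a fixed $T_2$. Together with interior estimates, it gives
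\[
|w_n|+\rho|\nabla w_n|+\rho^2|D^2w_n|\le C\rho^\tau.
\]
So $w_n\to0$ in $X$. Thus a whole neighborhood of the fixed element in $\mathcal S_k$ is represented by zeros of $\mathcal F$ in $\mathcal U$. By the Lindel\"of property, countably many such neighborhoods cover all the sets $\mathcal S_k$. Remove the corresponding sets $\mathcal B$ from $\mathcal D$. The remaining set is residual.

\textbf{Step 5.} Let $h$ belong to this residual set, and let $(\lambda,u)$ be a singular solution in $\Omega_h$. It is represented by a zero at which $\partial_\zeta\mathcal F$ is onto. By \eqref{index}, $k=1$ and $\partial_\zeta\mathcal F$ is injective.

Let $(\varphi,\mu,\eta)$ be a tame Jacobi field, and put
\[
\dot w=\rho^m\big(\varphi\circ\Phi+\tilde\chi_1\,\eta\cdot(\nabla u)\circ\Phi-b\mu\big).
\]
Near the singular point, $\dot w=W-b\mu\rho^m$. Tameness and interior estimates show that $\dot w\in X$. The function $\rho^{-m}\dot w+b\mu$ is the first variation of $u\circ\Phi$ when $u$, $\lambda$ and $\xi$ vary by $\varphi$, $\mu$ and $\eta$. So the first component of $\partial_\zeta\mathcal F(\dot w,\mu,\eta)$ is $\rho^{m+2}(\mathcal L\varphi-a\mu u)\circ\Phi=0$. The second component is $\mathcal P_\chi'(\mu,\varphi+\eta\cdot\nabla u)$, which vanishes by \eqref{dP0}. Injectivity gives $(\dot w,\mu,\eta)=0$, and then $\varphi=0$.
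\end{proof}

\section{Multiplicity}\label{S5}

\begin{proof}[Proof of Theorem \ref{T2}]
By Theorem \ref{generic}, we may assume that every element of $\mathcal Z$ is nondegenerate. Distances are taken in $\R\times H^1(\Omega)$, and we write $M=\|u\|_\infty$.

\textbf{Step 1.} We prove (1). By Theorem \ref{T1} and a diagonal argument, $\mathcal Z$ is nonempty and compact. Suppose that points $(\lambda^j,u^j)\in\mathcal Z$, all different from $(\lambda_*,u_*)\in\mathcal Z$, converge to it. Fix a ball $B$ compactly contained in $\Omega$ and in the neighborhood given by Lemma \ref{bdry}. By unique continuation,
\[
\delta_j:=|\lambda^j-\lambda_*|+\|u^j-u_*\|_{L^2(B)}>0.
\]
Choose a solution $(\lambda_j,u_j)$ within distance $\delta_j/j$ of $(\lambda^j,u^j)$, with $\|u_j\|_\infty^{-\kappa/m}\le\delta_j/j$. These solutions converge to $(\lambda_*,u_*)$. Proposition \ref{Prate} gives $\delta_j\le C\delta_j/j$, which is false for large $j$. So $\mathcal Z$ is finite. The $L^\infty$ bound follows from Theorem \ref{T1}(2).

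\textbf{Step 2.} We prove (2). We have
\[
\varepsilon_n^{\kappa-i\omega}=M_n^{-\kappa/m}e^{i\frac\omega m\log M_n},\qquad\frac\kappa m=\frac{(N-2)p-(N+2)}4.
\]
Since $\Lambda\ne0$ and $z_\infty\ne0$, we can write $\Lambda(z_\infty e^{is})=A\cos(s+\vartheta)$ with $A>0$. Now \eqref{rate2} is \eqref{rate}.

\textbf{Step 3.} We prove (3). Let $(\lambda_*,u_*)\in\mathcal Z$ be the limit of a sequence in $\mathcal C$ with $M\to\infty$. Choose $\delta>0$ so that distinct points of $\mathcal Z$ are at least $2\delta$ apart. By Theorem \ref{T1}(2), there is $K$ such that every solution with $M\ge K$ lies within $\delta/2$ of $\mathcal Z$.

Let $\mathcal N$ be the set of solutions with $M\ge K$ that lie within $\delta$ of $(\lambda_*,u_*)$. Uniform convergence of solutions implies convergence in $H^1$. So, in the topology of $\R\times C(\overline\Omega)$, $\mathcal N$ is open and closed among the solutions with $M\ge K$. Every sequence in $\mathcal N$ with $M\to\infty$ converges to $(\lambda_*,u_*)$. Hence \eqref{rate} holds uniformly on $\mathcal N$.

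Define $K_j$ by $\frac\omega m\log K_j+\vartheta=j\pi$. There is $j_0$ such that, for $j\ge j_0$, we have $K_j>K$ and
\begin{equation}\label{sign}
(-1)^j(\lambda-\lambda_*)\ge\frac A2K_j^{-\kappa/m}\qquad\text{on }\mathcal N\cap\{M=K_j\}.
\end{equation}
Let $j\ge j_0$, and let $\lambda'$ satisfy
\begin{equation}\label{close}
|\lambda'-\lambda_*|<\frac A2K_{j+1}^{-\kappa/m}.
\end{equation}
We claim that $(P_{\lambda'})$ has a solution with $K_j<M<K_{j+1}$. Suppose not, and consider
\[
\mathcal O=\mathcal C\cap\mathcal N\cap\Big(\{M>K_{j+1}\}\cup\{K_j<M\le K_{j+1},\ (-1)^{j+1}(\lambda-\lambda')>0\}\Big).
\]
By \eqref{sign} and \eqref{close}, the function $(-1)^{j+1}(\lambda-\lambda')$ is negative on $\mathcal N\cap\{M=K_j\}$ and positive on $\mathcal N\cap\{M=K_{j+1}\}$. By assumption, it does not vanish between these levels. Therefore $\mathcal O$ is open and closed in $\mathcal C$. It is nonempty by the choice of $(\lambda_*,u_*)$, and it does not contain the pair with $u\equiv0$. This contradicts the connectedness of $\mathcal C$, and the claim is proved.

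For $\lambda'=\lambda_*$, condition \eqref{close} holds for every $j\ge j_0$. So $(P_{\lambda_*})$ has infinitely many solutions. For $\lambda'\ne\lambda_*$, we use $K_j^{-\kappa/m}=e^{-\kappa(j\pi-\vartheta)/\omega}$. It shows that \eqref{close} holds for at least $\frac\omega{\pi\kappa}\log\frac1{|\lambda'-\lambda_*|}-C$ values of $j\ge j_0$. This completes the proof.
\end{proof}

\section{Appendix}

\subsection{Classification results}
In the next two lemmas, $\frac{N+1}{N-3}$ means $+\infty$ if $N=3$.

\begin{Lem}[{\cite[Theorem 6.1]{BV}}]\label{BVV}
Let $1<p<\frac{N+1}{N-3}$ and $0<(p-1)\ell<N-1$. Then every positive classical solution of $-\Delta_\theta\phi+\ell\phi=\phi^p$ on $\Sp$ is constant.
\end{Lem}

\begin{Lem}[\cite{Z}]\label{Zou}
Let $\frac{N+2}{N-2}<p<\frac{N+1}{N-3}$. Let $u$ be a positive classical solution of $-\Delta u=u^p$ in $\R^N$ with $u(x)=O(|x|^{-2/(p-1)})$ at infinity. Then $u$ is radially symmetric about some point.
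\end{Lem}

\subsection{Fredholm theory}
The following is the Fredholm and relative index theorem for cylindrical ends \cite{K,LM}, in the case that we use.

\begin{Lem}\label{Fred}
Let $S\subset\Omega$ have $k$ points, and let $X,Y$ be as in \eqref{XY}, with any $1<q<\infty$. Let $Q\in L^\infty(\Omega)$ tend to $p\ell$ at each point of $S$. If $\sigma\in\R$ is not the real part of a root of \eqref{roots}, then
\[
w\mapsto-\rho^{m+2}\Delta(\rho^{-m}w)-Qw
\]
is a Fredholm operator from $\rho^\sigma X$ to $\rho^\sigma Y$. Its index $\iota(\sigma)$ does not depend on $q$. For two such weights $\sigma_1<\sigma_2$, the difference $\iota(\sigma_1)-\iota(\sigma_2)$ is $k$ times the number of roots with real part in $(\sigma_1,\sigma_2)$. A root of degree $j$ is counted with the dimension of the space of spherical harmonics of degree $j$.
\end{Lem}

\subsection{Global branches}

\begin{Lem}[\cite{Ra}]\label{Rab}
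Let $p>1$, and consider zero Dirichlet data on a smooth bounded domain.
\begin{enumerate}
\item There is an unbounded connected subset of $\R\times C(\overline\Omega)$ that consists of $(\lambda_1,0)$ and of positive solutions of $-\Delta u=u^p+\lambda u$.
\item There is an unbounded connected subset of $[0,\infty)\times C(\overline\Omega)$ that consists of $(0,0)$ and of positive solutions of $-\Delta w=\mu(1+w)^p$.
\end{enumerate}
\end{Lem}

\end{document}
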